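\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[prop]{Definition}
\newtheorem{rk}[prop]{Remark}
\newtheorem{notations}[prop]{Notations}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Ms}{\mathbf{M}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}

\keywords{O-minimal structures, Lipschitz isotopy, Lipschitz retractions,
De Rham theory, finiteness principles}
\subjclass{14P10, 03C64, 32S60, 49Q15, 54C65}

\begin{document}
\title[Lipschitz isotopies in o-minimal structures]
{Lipschitz isotopies, retractions and De Rham theorem in arbitrary o-minimal structures}
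\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bi-Lipschitz triviality of definable families fails as soon as the exponential is
definable. We show that one half of it holds in every o-minimal structure on the real
field. A bounded definable family $(A_t)$ is trivialized, for small $t>0$, by ambient
homeomorphisms carrying $A_t$ onto $A_s$, $0<s\le t$, whose Lipschitz constants tend to
$1$ as $t\to0$, uniformly in $s$.

It follows that every definable germ has a Lipschitz conic structure and that every
compact definable set has the Lipschitz homotopy type of a polyhedron. We deduce a
De Rham theorem for $L^\infty$ cochains, the linear isoperimetric inequality, and a
monotonicity formula for mass minimizing currents in such sets. The proof replaces the
preparation theorem by a finiteness principle for one-sided Lipschitz vector fields.
\end{abstract}
\maketitle

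\section{Introduction}

In [SV], L. Shartser and G. Valette proved a De Rham theorem for bounded differential
forms on a compact semialgebraic set. Their main geometric tool is a Lipschitz
deformation retraction that respects a stratification. Valette later strengthened it to
the Lipschitz conic structure theorem [V2], [V3], on which much of the analysis on
subanalytic sets now rests. Its companion is the generic bi-Lipschitz triviality of
families, due in increasing generality to Mostowski [Mo], Parusi\'nski [Pa] and Valette
[V1] (see also [NV], [HY]). De Pauw and Hardt [DH] combined the two to obtain the linear
isoperimetric inequality on compact subanalytic sets.

This theory requires the o-minimal structure to be polynomially bounded. The
retractions are built by writing functions, up to bounded factors, as products of powers
of distances, and this cannot be done in the presence of the exponential. The
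triviality theorem actually becomes false. In the standard example, attributed to
Parusi\'nski, the sets
\begin{equation}\label{example}
\{(x,y):\ 0\le x\le 1,\ \ y(y-x^t)=0\},\qquad t>1,
\end{equation}
are pairwise not bi-Lipschitz equivalent. General structures do admit Verdier
stratifications [Lo], but the resulting isotopies need not be Lipschitz.

We prove that in every o-minimal structure the trivializations can be chosen Lipschitz,
provided that nothing is asked of their inverses beyond continuity (Theorems
\ref{isotopy} and \ref{hardt}). Moreover, the Lipschitz constants do not blow up when the
family degenerates: they tend to $1$. This uniformity is what the applications need. It
gives the retraction theorem, a De Rham theorem and the linear isoperimetric inequality
with no assumption on the structure, and it is precise enough to give a monotonicity
formula at singular points.

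The idea is as follows. Finitely many definable arcs $x(t)$ are automatically tangent to
any given stratification. A bounded definable function of $t$ has an integrable
derivative, so at each scale the velocities of these arcs agree with those of a dilation,
up to an integrable error. By definable choice this gives good velocities on every
configuration of $N$ points, with a uniform integrable bound. This use of arcs goes back
to Kurdyka's proof of the \L ojasiewicz inequality [Ku]. We then show that for $N=N(n)$
good velocities on all $N$-point configurations yield a vector field on a whole ball
which satisfies a one-sided Lipschitz condition (Theorem \ref{selection}).

This last step is modelled on the finiteness principles of Fefferman, Israel and Luli
[FIL] and of Fefferman and Shvartsman [FS]. We take from them the convex sets $\Gamma_l$,
the use of Helly's theorem, and the stopping time induction on the number of free
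directions. The new difficulty is that the rates of dilation are unbounded, so that the
errors made in gluing have to be absorbed by positivity. In the polynomially bounded
setting, two-sided Lipschitz selections of definable affine families appear in
[LD, Lemma 3.19].

Section \ref{sec_main} contains the statements. In Section \ref{sec_derham} we derive the
retraction theorem, the De Rham theorem and the other applications from the isotopy
theorem. In Section \ref{sec_isotopy} we construct the isotopies, assuming the selection
theorem, which is proved in Section \ref{sec_selection}.

\section{The Main Results}\label{sec_main}

\begin{notations}
We fix an o-minimal expansion of the real field, and {\bf definable} refers to it. By
[Sp] it remains o-minimal when the exponential is added, so we assume that $\exp$ is
definable. We use $C^1$ cell decomposition, definable choice, triangulation and Hardt's
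topological triviality as in [vdD]. The fibers of $A\subset\R^d\times\R^n$ are denoted by
$A_t$. We write $B(x,r)$ for an open ball, and $\B\subset\R^n$ is a closed ball centered
at $0$. Lipschitz conditions refer to the Euclidean distance.
\end{notations}

Our main theorem is the following.

\begin{thm}[Isotopy Theorem]\label{isotopy}
Let $A^1,\dots,A^\nu\subset(0,1)\times\B$ be definable. There exist $t_0>0$, a positive,
continuous and integrable function $m$ on $(0,t_0]$ with $tm(t)\to0$ as $t\to0$, and
homeomorphisms $h_{s,t}:\B\to\B$, $0<s\le t\le t_0$, such that, with
$\psi(t):=\int_0^tm$,
\begin{enumerate}
\item $h_{t,t}=\mathrm{id}$, $\ h_{r,s}\circ h_{s,t}=h_{r,t}$, and
$h_{s,t}(A^i_t)=A^i_s$ for all $i$;
\item $|h_{s,t}(x)-h_{s,t}(y)|\le e^{\psi(t)-\psi(s)}|x-y|$;
\item $|h_{s,t}(x)-x|\le\psi(t)-\psi(s)$.
\end{enumerate}
\end{thm}

These properties imply, for $s'\le s\le t\le t'$,
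\begin{equation}\label{time}
|h_{s,t}-h_{s',t}|\le\psi(s)-\psi(s'),\qquad
|h_{s,t'}-h_{s,t}|\le e^{\psi(t)}(\psi(t')-\psi(t)).
\end{equation}
In particular $h_{0,t}:=\lim_{s\to0}h_{s,t}$ exists and is $e^{\psi(t)}$-Lipschitz. With
several parameters we obtain a Lipschitz form of Hardt's theorem.

\begin{thm}\label{hardt}
Let $A^1,\dots,A^\nu\subset\R^d\times\B$ be definable. There is a finite partition of
$\R^d$ such that, for any $\tau,\tau'$ in the same piece, some Lipschitz homeomorphism of
$\B$ maps $A^i_\tau$ onto $A^i_{\tau'}$ for all $i$.
\end{thm}

By \eqref{example}, in neither theorem can the inverse maps be required to be Lipschitz.

\begin{thm}[Retraction Theorem]\label{retraction}
Let $X_1,\dots,X_\nu\subset\R^n$ be definable and let $\eps>0$. If $\B$ is small enough,
there is a Lipschitz map $r:\B\times[0,1]\to\B$, $(x,\tau)\mapsto r_\tau(x)$, such that
\begin{enumerate}
\item $r_1=\mathrm{id}$, $\ r_\tau\circ r_{\tau'}=r_{\tau\tau'}$, and
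$|r_\tau(x)|=\tau|x|$;
\item for $\tau>0$, $r_\tau$ is a homeomorphism onto $\tau\B$ that maps $X_i\cap\B$ onto
$X_i\cap\tau\B$ for all $i$;
\item $r_\tau$ is $(1+\eps)\tau$-Lipschitz.
\end{enumerate}
\end{thm}

A cusp is not a Lipschitz neighborhood retract. The next theorem says that it is one up
to Lipschitz homotopy.

\begin{thm}\label{homotopy}
Let $X\subset\R^n$ be compact and definable and let $\eps>0$. There exist an open set
$U\supset X$ and a $(1+\eps)$-Lipschitz map $f:U\to X$ such that $f|_X$ is Lipschitz
homotopic in $X$ to the identity. Every triangulation $|K|\to X$ is homotopic to a
Lipschitz homotopy equivalence.
\end{thm}

\begin{df}
Denote by $\mathbf I_k(X)$ and $\mathbf N_k(X)$ the integral and the normal $k$-currents
with compact support in $X$, and by $\Ms$ the mass [F]. An {\bf $L^\infty$ cochain} of
degree $k$ on $X$ is a linear map $\omega:\mathbf N_k(X)\to\R$ for which there is $C$ with
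$$|\omega(T)|\le C\,\Ms(T),\quad|\omega(\pa S)|\le C\,\Ms(S)\qquad
(T\in\mathbf N_k(X),\ S\in\mathbf N_{k+1}(X)).$$
These cochains form a complex under $d\omega:=\omega\circ\pa$, with cohomology
$H^k_\infty(X)$. The two inequalities are those that define Whitney's flat cochains. On
an open subset of $\R^n$ they characterize bounded forms with bounded exterior derivative
[W].
\end{df}

\begin{thm}[De Rham]\label{derham}
Let $X\subset\R^n$ be compact and definable.
\begin{enumerate}
\item The homology of $\mathbf I_\bullet(X)$ (resp. $\mathbf N_\bullet(X)$) is the singular
homology of $X$ with integer (resp. real) coefficients.
\item There is $C$ such that for every $S$ in $\mathbf I_{k+1}(X)$ (resp.
$\mathbf N_{k+1}(X)$) there is $S'$ in the same group with $\pa S'=\pa S$ and
$\Ms(S')\le C\,\Ms(\pa S)$.
\item Evaluation on cycles is an isomorphism $H^k_\infty(X)\to H^k(X;\R)$.
\end{enumerate}
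\end{thm}

We call $T\in\mathbf I_k(X)$ {\bf minimizing in $X$} if $\Ms(T)\le\Ms(T+\pa S)$ for all
$S\in\mathbf I_{k+1}(X)$.

\begin{thm}[Monotonicity formula]\label{monotone}
Let $X\subset\R^n$ be closed and definable, with $0\in X$. There is an increasing function
$\psi$ with $\psi(0+)=0$ such that for every $T\in\mathbf I_k(X)$, $k\ge1$, which is
minimizing in $X$ and has $0\notin\operatorname{spt}\pa T$, the function
$$t\mapsto e^{2k\psi(t)}\,t^{-k}\,\|T\|(B(0,t))$$
is nondecreasing for small $t$. In particular $T$ has a finite density at $0$. Every
blow-up limit of $T$ at $0$ is a cone (possibly zero).
\end{thm}

\begin{rk}
Our maps come from vector fields, like those of [Mo] and [Pa], and we do not claim that
they are definable. This is why Theorem \ref{derham} concerns $L^\infty$ cochains rather
than the stratified smooth forms of [SV]. For subanalytic sets the retraction of [V3] is
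definable, with Lipschitz constant $C\tau$.
\end{rk}

\section{Lipschitz Retractions and De Rham Theorem}\label{sec_derham}

In this section we take Theorem \ref{isotopy} for granted.

\begin{proof}[Proof of Theorem \ref{retraction}]
Apply Theorem \ref{isotopy} in the unit ball to the constant family $S^{n-1}$ and to the
links $\{\theta\in S^{n-1}:t\theta\in X_i\}$. For $\theta\in S^{n-1}$ and
$0<t\le t_1\le t_0$ set
$$r_\tau(t\theta):=\tau t\,h_{\tau t,t}(\theta),\qquad r_\tau(0):=0 .$$
Properties (1) and (2) are immediate. Let $\mu:=\sup_{t\le t_1}tm(t)$ and take $t_1$ so
small that $e^{\psi(t_1)}\le2$. By \eqref{time}, the curve $t\mapsto h_{\tau t,t}(\theta)$
has speed at most $\tau m(\tau t)+2m(t)\le3\mu/t$. Computing in polar coordinates, we find
that $r_\tau$ is $(e^{\psi(t_1)}+3\mu)\tau$-Lipschitz. This gives (3) for $t_1$ small.
Finally, the curve $\tau\mapsto r_\tau(t\theta)$ has speed at most $(1+\mu)t$.
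\end{proof}

\begin{proof}[Proof of Theorem \ref{homotopy}]
Apply Theorem \ref{isotopy} to the constant family $X$ and to the family
$U_t:=\{x:\dist(x,X)<t\}$. For small $t$ the map $f:=h_{0,t}$ is $(1+\eps)$-Lipschitz and
sends $U:=U_t$ into $X$. By \eqref{time}, the maps $h_{\psi^{-1}(u),t}|_X$,
$0\le u\le\psi(t)$, form a Lipschitz homotopy $H$ in $X$ from $f|_X$ to the identity.

Let $Z$ be a compact subset of a Euclidean space. A continuous map $\varphi:Z\to X$ is
homotopic in $U$ to a nearby Lipschitz map $\varphi'$. It is therefore homotopic in $X$ to
the Lipschitz map $f\circ\varphi'$. Now let $\varphi_0,\varphi_1:Z\to X$ be homotopic
Lipschitz maps. Approximate the homotopy by a Lipschitz map, and join its ends to
$\varphi_0$ and $\varphi_1$ by segments. This gives a Lipschitz homotopy in $U$. Composing
it with $f$ and using $H$ at both ends gives one in $X$. The last assertion follows from
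these two facts, applied to $X$ and to $|K|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{derham}]
For a compact polyhedron $P$, statements (1) and (2) are known ([FF], [F, 4.4], [DH]). By
Theorem \ref{homotopy} there are Lipschitz maps $\varphi:X\to P$ and $\chi:P\to X$, inverse
to each other up to Lipschitz homotopy. Statement (1) for $X$ follows from the homotopy
formula for currents.

Let $H$ be a Lipschitz homotopy from $\chi\circ\varphi$ to the identity and let
$T=\pa S$. Choose $S_P$ in $P$ with $\pa S_P=\varphi_\#T$ and
$\Ms(S_P)\le C\,\Ms(\varphi_\#T)$. Then $S':=\chi_\#S_P+H_\#([0,1]\times T)$ satisfies (2).

Every class in $H^k(P;\R)$ is represented by a smooth closed form $\alpha$ defined near $P$,
and $T\mapsto(\varphi_\#T)(\alpha)$ is an $L^\infty$ cocycle on $X$. So the map in (3) is
onto. Suppose that a cocycle $\omega$ vanishes on cycles. If $k=0$ then $\omega=0$. If
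$k\ge1$ then $\eta(\pa S):=\omega(S)$ is well defined on $\pa\mathbf N_k(X)$, and by (2) it
is bounded by a multiple of the mass. A Hahn--Banach extension of $\eta$ to
$\mathbf N_{k-1}(X)$ is an $L^\infty$ cochain with $d\eta=\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{monotone}]
Apply Theorem \ref{isotopy} in the unit ball to $A_t:=\{x:|x|\le1,\ tx\in X\}$. We may
assume that $tm(t)\le1$ on $(0,t_0]$. Let $T_t$ be the restriction of $T$ to $B(0,t)$ and
let $\mu(t):=\Ms(T_t)$. For almost every $t$ the current $T_t$ is integral. Fix a small $t$
of this kind and put
$$H_\sigma(x)=H(\sigma,x):=\sigma h_{\sigma,t}(x/t),\qquad 0<\sigma\le t .$$
The map $H_\sigma$ sends $X\cap\overline{B(0,t)}$ into $X$ and has Lipschitz constant at
most $\kappa(\sigma):=(\sigma/t)e^{\psi(t)-\psi(\sigma)}\le1$. Also $H_t=\mathrm{id}$ and
$|\pa_\sigma H|\le1+\sigma m(\sigma)$. Comparing $T$ with
$$T-\pa H_\#([s,t]\times T_t)=(T-T_t)+H_{s\#}T_t+H_\#([s,t]\times\pa T_t),$$
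we obtain
$$\mu(t)\le\kappa(s)^k\mu(t)+(t-s)\sup_{s\le\sigma\le t}(1+\sigma m(\sigma))\,\Ms(\pa T_t).$$
Letting $s\to t$ gives $k(1/t-m)\mu\le(1+tm)\Ms(\pa T_t)$, and hence
$k(1/t-2m)\mu\le\Ms(\pa T_t)$.

By slicing, the measure $\Ms(\pa T_t)\,dt$ is the image under $x\mapsto|x|$ of
$(|x^\top|/|x|)\,\|T\|$, where $x^\top$ is the component of $x$ tangent to $T$. Therefore,
as measures,
$$d\big(e^{2k\psi}t^{-k}\mu\big)\ \ge\ t^{-k}\big(d\mu-\Ms(\pa T_t)\,dt\big)\ \ge\ 0 .$$
This is the monotonicity. It also shows that $|x|^{-k-2}|x-x^\top|^2$ is
$\|T\|$-integrable near $0$. Consequently any weak limit $T_0$ of the dilates of $T$
satisfies $x\wedge T_0=0$. Since $\pa T_0=0$, the homotopy formula shows that $T_0$ is
invariant under dilations.
\end{proof}

\section{Lipschitz Isotopies}\label{sec_isotopy}

We first state the selection theorem, in which definability plays no role. Set
$$L(u):=(1+|\log u|)^2 .$$

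\begin{df}
Suppose that we are given closed convex sets $F(x)\subset\R^n$ for $x\in B(0,1)$, a function
$\Lambda:(0,\infty)\to[0,\infty]$ and a number $M>0$. Let $E\subset B(0,1)$ and
$\Sigma\subset(0,1]$ be finite. An {\bf $M$-solution} on $(E,\Sigma)$ is a pair of maps
$v:E\cup\{0\}\to\R^n$ and $\lambda:\Sigma\cup\{1\}\to\R$ such that $v(0)=0$, $\lambda(1)=0$
and, for all points $x,y$ and all scales $r,s$ in their domains,
\begin{enumerate}
\item[(S1)] $v(x)\in F(x)$ and $\lambda(r)\le\Lambda(r)$;
\item[(S2)] $|v(y)-v(x)-\lambda(r)(y-x)|\le Mr$ if $|y-x|\le100r$;
\item[(S3)] $-M\le\lambda(s)-\lambda(r)\le ML(r/s)$ if $s\le100r$.
\end{enumerate}
\end{df}

\begin{thm}[Selection Theorem]\label{selection}
There are positive constants $N,C_0,\eps_0$, depending only on $n$, with the following
property. Suppose that there is an $M$-solution on $(E,\Sigma)$ whenever
$\#E,\#\Sigma\le N$. Then for every $\delta>0$ there is a smooth vector field $v$ on
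$B(0,\eps_0)$ such that
\begin{gather*}
\dist(v(x),F(x))\le\delta,\qquad|v(x)|\le C_0M,\qquad
\langle Dv(x)\xi,\xi\rangle\ge-C_0M|\xi|^2,\\
|v(x)-v(y)|\le C_0\,\rho\,(M+\Lambda(\rho))\quad\text{whenever }|x-y|\le\rho .
\end{gather*}
\end{thm}

The lower bound on $Dv$ will make the flow Lipschitz in one direction of time. The last
inequality, used at a sparse sequence of scales, will prevent trajectories from merging.

\subsection{Integrability in definable families}
In this subsection all sets and functions are definable, and ``integrable'' means
integrable near $0^+$. A bounded function of one variable has an integrable derivative. If
$f$ is integrable and $g>0$ is not, then $f/g\to0$ at $0^+$. A set is {\bf thin} if its
interior is empty.

\begin{lem}\label{box}
Let $f(x,s)$ be defined for $x\in Y\subset\R^d$ and $0<s<a(x)$. Outside a thin set, every
point of $Y$ has the following property. For each small closed box $O$ centered at it, there
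are $x^\pm\in O$ and $a>0$ such that on $O\times(0,a)$ the function $f$ is $C^1$ and
$f(x^-,s)\le f(x,s)\le f(x^+,s)$.
\end{lem}

\begin{proof}
Take a cell decomposition on whose open cells $f$ is $C^1$ and each $\pa f/\pa x_i$ has
constant sign. If $O$ lies in an open cell of $\R^d$, then $O\times(0,a)$ lies in a single
cell for small $a$. Take suitable vertices of $O$ for $x^\pm$.
\end{proof}

\begin{df}
A set $Z\subset\R^2$ is {\bf critical} if it contains a band
$$\{(s,g):\ 0<s<a,\ \ b_-(s)<g<b_+(s)\},$$
where $b_\pm>0$, the function $b_-$ is integrable and $b_+$ is not. For
$Z\subset\R^d\times\R^2$ we put $Z^\flat:=\{x:Z_x\text{ is critical}\}$.
\end{df}

Near $s=0$ such a band contains the graph of the integrable function $2b_-$ and the graph of
the non-integrable function $b_+/2$. A finite intersection of critical sets is critical. In a
cell decomposition of $\R^2$ compatible with $\{s=0\}$, $\{g=1\}$ and $\{sg=1\}$, exactly one
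cell is critical, and it is a band as above. Thus the critical sets form an ultrafilter of
definable sets, that is, a complete type over $\R$.

The theorem of Marker and Steinhorn [MS] implies that every type over an o-minimal structure
on $\R$ is definable. For our type this means that \emph{$Z^\flat$ is always definable}. It
follows that the band in $Z_x$ can be chosen to depend definably on $x\in Z^\flat$. It also
follows that the set of $x$ for which a function $f(x,\cdot)\ge0$ is integrable is definable,
since this set is $\{g>f\}^\flat$.

The operation $\flat$ commutes with Boolean operations and takes thin sets to thin sets.
Applying Lemma \ref{box} to $b_\pm(x,s)$, we find an open set $Z^\circ\subset Z^\flat$, with
$Z^\flat\setminus Z^\circ$ thin, such that
\begin{equation}\label{uniform}
\text{for every compact }Y\subset Z^\circ\text{ there is a critical }Z'\text{ with }
Y\times Z'\subset Z .
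\end{equation}
Here $Y$ need not be definable, since it is covered by finitely many boxes.

A {\bf corner} in $\R^{k+1}$ is an open cell of the form
$$\{0<t<a_0,\ \ 0<\rho_1<a_1(t),\ \dots,\ 0<\rho_k<a_k(t,\rho_1,\dots,\rho_{k-1})\}.$$
By cell decomposition, two corners contain a common corner, and of a set and its complement
exactly one contains a corner.

\begin{lem}\label{derivation}
On a corner, let $M(t)>0$ be non-integrable, let $g_i(t,\rho_1,\dots,\rho_i)>0$ be integrable
with respect to $\rho_i$ for $i=1,\dots,k$, and let finitely many bounded functions $f_j$ be
given. Then on a smaller corner the $f_j$ are $C^1$ and of constant sign, and there is a
vector field $\pa=\pa_t+\sum c_i\pa_{\rho_i}$ such that
$$0<c_i\le1/g_i,\qquad|\pa f_j|<M,\qquad\pa f_j>-Mf_j\ \text{ if }f_j>0 .$$
\end{lem}

\begin{proof}
We use induction on $k$ and shrink the corner freely. Let $k=0$. Then $|f_j'|<M$ because
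$f_j'$ is integrable. If $f_j>0$ and $f_j'\le-Mf_j$ near $0$, then $f_j$ is unbounded, which
is excluded.

Let $k>0$. Write $x=(t,\rho_1,\dots,\rho_{k-1})$ and $s=\rho_k$, and put
$f_j^0(x):=\lim_{s\to0}f_j(x,s)$. We may assume that the $f_j$ and $f_j^0$ are $C^1$, and that
they and their partial derivatives have constant signs. For $x$ outside a thin set,
$\pa_{x_i}f_j\to\pa_{x_i}f_j^0$ as $s\to0$. Otherwise the difference would be bounded away from
zero, with constant sign, on some $O\times(0,a)$, and integration in $x_i$ would contradict
$f_j\to f_j^0$. Let $\pa'$ be the field given by the induction hypothesis for the $f_j^0$. Let
$J$ be the set of $j$ with $f_j>0$ and $f_j^0=0$. For such $j$ we have $\pa_sf_j>0$.

{\bf Claim:} If $j\in J$ and $\pa_{x_i}f_j\ne0$, then $h:=\pa_sf_j/|\pa_{x_i}f_j|$ is
non-integrable in $s$ for $x$ outside a thin set.

If not, Lemma \ref{box} gives a box $O$ on which $h(x,s)\le h^+(s)$ and
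$f_j(x,s)\le f^+(s)$, where $h^+$ is integrable and $f^+\to0$. Start at the center of $O$ with
$s$ small and follow the level curve of $f_j$ in the $(x_i,s)$-plane. It satisfies
$|dx_i/ds|=h\le h^+$, so it stays over $O$ as $s$ decreases to $0$. On this curve $f_j$ is a
positive constant, which contradicts $f^+\to0$. The claim follows.

Now set
$$c_k:=s+\sum_{j\in J}\frac{|\pa'f_j|}{\pa_sf_j},\qquad\pa:=\pa'+c_k\pa_s .$$
The minimum of finitely many germs is one of them, so by the claim $1/c_k$ is non-integrable in
$s$. Hence $c_kg_k\to0$ and $c_k\pa_sf_j\to0$ as $s\to0$, and so $\pa f_j\to\pa'f_j^0$ for all
$j$. For $j\in J$ we have $\pa f_j\ge0$ by construction. Thus for every $x$ in a corner all
the required inequalities hold for small $s$, and therefore they hold on a corner.
\end{proof}

\subsection{Solutions on finite sets}\label{finite}
Let $T\subset\R^d$ be open and definable and let $e\in\R^d\setminus\{0\}$. Fix a $C^1$ cell
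decomposition of $T\times\R^n$ all of whose cells project onto $T$. Define the nonempty affine
spaces
$$F_\tau(x):=\{w\in\R^n:\ (e,w)\text{ is tangent at }(\tau,x)\text{ to the cell containing }
(\tau,x)\}.$$
Let $N$ be as in Theorem \ref{selection}. Let $W_N$ be the set of tuples
$$(\tau,M,\rho_1,g_1,\dots,\rho_N,g_N),\qquad\tau\in T,\quad M,g_i>0,\quad
1>\rho_1>\dots>\rho_N>0,$$
for which the hypothesis of that theorem holds with $F=F_\tau$,
$\Lambda(\rho_i)=1/(\rho_ig_i)$, and $\Lambda=\infty$ at all other scales. This set is
definable.

Let $W^*\subset T\times\R$ be obtained from $W_N$ by applying $\flat$ $N$ times. It is stable
under increasing $M$. Put also $W_{k-1}:=W_k^\circ$ for $k=N,\dots,1$. Then $W_0$ is an open
subset of $W^*$, and $W^*\setminus W_0$ is thin.

\begin{lem}\label{solvable}
Suppose that $\tau(t):=\tau_0+te\in T$ for small $t>0$. Then the set
$\{(t,M):(\tau(t),M)\in W^*\}$ is critical.
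\end{lem}

\begin{proof}
Otherwise its complement is critical, and contains the graph of a non-integrable function
$M(t)>0$. Unwinding the definition of $W^*$, we successively find definable functions
$g_i(t,\rho_1,\dots,\rho_i)>0$, integrable in $\rho_i$, such that on a corner
$$(\tau(t),M(t),\rho_1,g_1,\dots,\rho_N,g_N)\notin W_N .$$
We may assume that $1>\rho_1>\dots>\rho_N$ there. By definable choice there are definable maps
$x_1,\dots,x_N$ and $r_1,\dots,r_N$ on the corner such that at no point is there an
$M(t)$-solution on $(\{x_j\},\{r_j\})$. Add $x_0=0$ and $r_0=1$ to these lists.

Shrink the corner so that all these maps are $C^1$ and each $(\tau(t),x_j)$ stays in one cell.
Arrange also that each of the relations $x_i=x_j$, $r_i=r_j$, $r_i=\rho_j$,
$|x_i-x_j|\le100r_k$ and $r_i\le100r_j$ holds everywhere or nowhere. Apply Lemma
\ref{derivation}, with $M/n$ in place of $M$, to the following bounded functions:
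\begin{itemize}
\item the components of $(y-x)/r$, for the triples that occur in (S2);
\item $s/r$ and $\ell/(1+|\ell|)$, where $\ell:=\log(s/r)$, for the pairs that occur in (S3).
\end{itemize}
Put $v(x_j):=\pa x_j$ and $\lambda(r_j):=\pa r_j/r_j$. Condition (S1) holds because
$\pa\tau=e$ and $\pa\rho_i\le1/g_i$. Conditions (S2) and (S3) follow from the identities
\begin{gather*}
v(y)-v(x)-\lambda(r)(y-x)=r\,\pa\Big(\frac{y-x}r\Big),\\
\lambda(s)-\lambda(r)=\frac{\pa(s/r)}{s/r}=L(r/s)\,\pa\Big(\frac{\ell}{1+|\ell|}\Big).
\end{gather*}
So $(v,\lambda)$ is an $M(t)$-solution, a contradiction.
\end{proof}

\subsection{Proof of the Isotopy Theorem}
After a dilation we assume that $\B$ has radius $\eps_0/4$. This only changes $m$ by a constant
factor. Let $K$ be a finite simplicial complex and let $\Phi:T\times|K|\to\B$ be a continuous
definable map such that each $\Phi_\tau:|K|\to\B$ is a homeomorphism. Suppose that the cell
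decomposition of Subsection \ref{finite} is compatible with the family
$(\Phi_\tau(\Delta))_{\tau\in T}$ for every closed simplex $\Delta$.

\begin{prop}\label{flow}
Let $\tau(t)=\tau_0+te$, and let $M$ be a continuous, definable and integrable function on
$(0,t_0]$ with $(\tau(t),M(t))\in W_0$ for all $t$. Then there are homeomorphisms $h_{s,t}$
satisfying (1)--(3) of Theorem \ref{isotopy} for the families
$\Delta_t:=\Phi_{\tau(t)}(\Delta)$, with $m:=2C_0M$.
\end{prop}

\begin{proof}
{\bf STEP 1: Barriers.}
Let $I_j:=[2^{-j}t_0,t_0]$ for $j\ge1$. We construct $C^1$ functions
$\rho_j:I_j\to(0,2^{-j})$, with $\max\rho_{j+1}<\min\rho_j$, and continuous functions $g_j>0$
on $I_j$, such that
\begin{equation}\label{barrier}
\rho_j'>2C_0(M\rho_j+1/g_j),
\end{equation}
and such that for $j_1<\dots<j_k$ with $k\le N$ we have, on $I_{j_1}$,
\begin{equation}\label{tuples}
(\tau,M,\rho_{j_1},g_{j_1},\dots,\rho_{j_k},g_{j_k})\in W_k .
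\end{equation}
Suppose that this is done for the indices less than $j$. The corresponding tuples with $k<N$
describe compact subsets of the sets $W_k$ (for $k=0$ we let $t$ run over $I_j$). By
\eqref{uniform} there is a critical set $Z$ such that any of these tuples, followed by any
point of $Z$, belongs to $W_{k+1}$.

Choose a continuous non-integrable function $0<g(s)\le1/s$ whose graph lies in $Z$ for small
$s$. Let $\rho_j$ solve $\rho'=c/g(\rho)$, where $c>2C_0(1+\max_{I_j}M)$ and $\rho_j(t_0)>0$ is
very small. Since $\int_0g=\infty$, the solution remains positive at all earlier times. The
functions $\rho_j$ and $g_j:=g\circ\rho_j$ have the required properties.

{\bf STEP 2: Approximate vector fields.}
Fix $\delta>0$. Given $t$, put $\Lambda(\rho_j(t)):=1/(\rho_j(t)g_j(t))$ for all $j$ with
$t\in I_j$, and $\Lambda:=\infty$ at the other scales. A set of $N$ scales contains at most $N$
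of the $\rho_j(t)$. So by \eqref{tuples} Theorem \ref{selection} applies to $F_{\tau(t)}$,
$\Lambda$ and $M(t)$. Use it with $\delta/2$ and approximate the resulting field in $C^1(3\B)$.
In view of \eqref{barrier}, we obtain a polynomial field $v$ with rational coefficients such
that on $3\B$:
\begin{enumerate}
\item[(a)] $\dist(v,F_{\tau(t)})\le\delta$, $\ |v|\le m(t)$, and
$\langle Dv\,\xi,\xi\rangle\ge-m(t)|\xi|^2$;
\item[(b)] $|v(x)-v(y)|<\rho_j'(t)$ if $j\le1/\delta$, $t\in I_j$ and $|x-y|\le2\rho_j(t)$.
\end{enumerate}
For fixed $v$, (a) is a definable condition on $t$ and (b) is an open one. Hence $(0,t_0]$ is a
countable disjoint union of intervals and points, on each of which a single $v$ satisfies both.
This defines a time dependent field $v(t,x)$.

{\bf STEP 3: Trajectories.}
By Carath\'eodory's theorem we can solve $x'(s)=v(s,x(s))$ backward in time from any
$x(t)\in\B$, as long as $x(s)$ stays in the interior of $3\B$. By (a), any two solutions satisfy
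\begin{equation}\label{gronwall}
|x(s)-y(s)|\le e^{\psi(t)-\psi(s)}|x(t)-y(t)|,\qquad|x(s)-x(t)|\le\psi(t)-\psi(s).
\end{equation}
In particular backward solutions are unique.

Let $x(t)\in\Delta_t$ and consider the continuous function $d(s):=\dist(x(s),\Delta_s)$. Outside
a countable set of times $s$ the differential equation holds in the classical sense. At such a
time let $y\in\Delta_s$ be a point nearest to $x(s)$, and choose $w\in F_{\tau(s)}(y)$ with
$|w-v(s,y)|\le\delta$. The cell containing $(\tau(s),y)$ projects submersively onto $T$. So
there is a $C^1$ curve $y(\sigma)\in\Delta_\sigma$ with $y(s)=y$ and $y'(s)=w$. Comparing $x$
with this curve and using (a), we get
$$d(s-\eta)\le d(s)+\eta\,(m(s)d(s)+\delta)+o(\eta)\qquad(\eta\to0^+).$$
A Dini inequality for a continuous function that holds outside a countable set can be
integrated. Thus $d(s)\le\delta t_0e^{\psi(t_0)}$. For small $\delta$ the solutions therefore
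stay in $2\B$ and exist on $(0,t]$.

Suppose that $j\le1/\delta$, $s\in I_j$ and $|x(t)-y(t)|>\rho_j(t)$. By (b), the function
$|x-y|-\rho_j$ is nonincreasing near each of its zeros in $I_j$. It is positive at $t$, so it
has no last zero in $[s,t]$. Hence
\begin{equation}\label{separate}
|x(s)-y(s)|>\rho_j(s).
\end{equation}

{\bf STEP 4: Passage to the limit.}
By \eqref{gronwall}, the maps $(s,t,x(t))\mapsto x(s)$ are equicontinuous as $\delta\to0$. Let
$h_{s,t}$ be a uniform limit along a subsequence. Properties (2) and (3) and the composition law
follow from \eqref{gronwall}, and Step 3 gives $h_{s,t}(\Delta_t)\subset\Delta_s$. The barriers
do not depend on $\delta$, so \eqref{separate}, for large $j$, shows that $h_{s,t}$ is
injective. Finally, $\Phi_{\tau(s)}^{-1}\circ h_{s,t}\circ\Phi_{\tau(t)}$ maps every closed
simplex of $K$ into itself. A continuous self-map of a simplex that maps each face into itself
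has degree one and is onto. So $h_{s,t}$ is a homeomorphism of $\B$ and
$h_{s,t}(\Delta_t)=\Delta_s$.
\end{proof}

A bijection that preserves all closed simplices also preserves all unions of open simplices.

\begin{proof}[Proof of Theorem \ref{isotopy}]
Take $e=1$ and a small interval $T=(0,a)$. By Hardt's theorem and triangulation there is $\Phi$
as above such that each $A^i_t$ is the image under $\Phi_t$ of a fixed union of open simplices.
By Lemma \ref{solvable} the set $W^*$ is critical. Thin sets are not critical, so $W_0$ is
critical too. It therefore contains the graph of a continuous, definable and integrable function
$M$ on some $(0,t_0]$. Now apply Proposition \ref{flow}. Since $1/t$ is not integrable,
$tm(t)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hardt}]
We use induction on $d$. A thin subset of $\R^d$ is a finite union of cells, each definably
homeomorphic to a space $\R^{d'}$ with $d'<d$. So thin sets may be discarded. We may then work
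over an open cell $T$ carrying $\Phi$ and a cell decomposition as above, each $A^i_\tau$ being
the image of a fixed union of open simplices.

Let $e$ be plus or minus a coordinate vector. By Lemma \ref{solvable}, the set of $\tau$ for
which $W^*_\tau$ is empty contains no segment parallel to $e$, so it is thin. The other fibers
$W^*_\tau$ contain half-lines. Hence the projection of $W_0$ covers $T$ up to a thin set. Remove
these $2d$ closed thin subsets from $T$.

Two points in the same component of what remains are joined by a polygonal path parallel to the
axes. Each $W_0$ is open, so the path can be cut into finitely many segments to which
Proposition \ref{flow} applies with a constant $M$, the vector $e$ being opposite to the
direction of travel. The composition of the resulting homeomorphisms is the required map.
\end{proof}

\section{Proof of the Selection Theorem}\label{sec_selection}

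\subsection{Jets and the induction hypothesis}
Dividing $F$, $\Lambda$ and $\delta$ by $M$, we assume that $M=1$. A {\bf jet} is a vector field
$P(z)=b+\lambda z$ with $b\in\R^n$ and $\lambda=:\lambda(P)\in\R$. A {\bf ball} is a pair
$p=(x,r)$ with $B(x,r)\subset B(0,1)$. For $q=(y,s)$ we write $q\prec p$ if $|y-x|\le100r$ and
$s\le100r$. The jet of a solution $(v,\lambda)$ at $p$ is $z\mapsto v(x)+\lambda(r)(z-x)$.

Let $N_0:=0$ and $N_{l+1}:=(n+2)N_l+1$. As in [FS], let $\Gamma_l(p)$ be the set of jets $P$ such
that, whenever $\#E,\#\Sigma\le N_l$, some solution on $(E\cup\{x\},\Sigma\cup\{r\})$ has jet $P$
at $p$. From now on we write $\Lambda$ for $1+\Lambda$, so that $\Lambda\ge1$. With
$\lambda_*=-1$ we have:
\begin{enumerate}
\item[($\Gamma$1)] The sets $\Gamma_l(p)$ are convex and decrease with $l$. If
$P\in\Gamma_0(x,r)$, then $P(x)\in F(x)$ and $\lambda_*\le\lambda(P)\le\lambda_*+\Lambda(r)$.
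\item[($\Gamma$2)] If $P\in\Gamma_{l+1}(x,r)$ and $(y,s)\prec(x,r)$, there is
$Q\in\Gamma_l(y,s)$ with
$$|Q(y)-P(y)|\le r,\qquad-1\le\lambda(Q)-\lambda(P)\le L(r/s).$$
\end{enumerate}
The first property is clear. For the second, let $\#E,\#\Sigma\le N_l$ and consider the solutions
on $(E\cup\{x,y\},\Sigma\cup\{r,s\})$ that have jet $P$ at $(x,r)$. Their jets at $(y,s)$ form a
compact convex subset of $\R^{n+1}$. Any $n+2$ of these subsets meet, by the choice of $N_{l+1}$.
By Helly's theorem they have a common point $Q$. We call $Q$ a {\bf transport} of $P$ to $(y,s)$.

\begin{df}
Fix $\delta>0$. An affine vector field $g$ is {\bf $C$-good} on $B(x_0,r)$ if there is a smooth
field $v$ on this ball, called a {\bf witness}, such that $\dist(v(x),F(x))\le\delta$ for all $x$
and such that $f:=v-g$ satisfies
$$|f|\le Cr,\qquad\langle Df\,\xi,\xi\rangle\ge-C|\xi|^2,\qquad
|f(x)-f(x')|\le C\rho\Lambda(\rho)\ \text{ if }|x-x'|\le\rho .$$
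Put $A:=50n$. A jet $P\in\Gamma_l(x,r)$ is {\bf $(k,l)$-wide} at $(x,r)$ if there is a
$k$-dimensional subspace $V\subset\R^n$ such that for every $u\in V$ with $|u|\le Ar$ some
$P'\in\Gamma_l(x,r)$ satisfies $P'(x)=P(x)+u$ and $|\lambda(P')-\lambda(P)|\le1$.
\end{df}

We prove the following statement by downward induction on $k$, for all systems that satisfy
($\Gamma$1), with some $\lambda_*$, and ($\Gamma$2).
\medskip

\noindent$\mathbf{(H_k)}$: \emph{There are $l_k\ge1$, $0<\eps_k\le1/2$ and $C_k$, depending only
on $n$ and $k$, such that every $(k,l_k)$-wide jet at $(x,r)$ is $C_k$-good on $B(x,\eps_kr)$.}
\medskip

Theorem \ref{selection} follows from $\mathbf{(H_0)}$ with $N:=N_{l_0}$, since its hypothesis
says that the zero jet belongs to $\Gamma_{l_0}(0,1)$. The statement $\mathbf{(H_{n+1})}$ is
vacuous.

\subsection{The induction step}
Assume $\mathbf{(H_{k+1})}$ and put $l:=l_{k+1}$, $\eps:=\eps_{k+1}$, $l_k:=l+3$. Let $P$ be
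$(k,l+3)$-wide at $(x,r)$. All our notions are invariant under subtracting a jet, translating and
rescaling. So we may assume that $P=0$ and $(x,r)=(0,1)$. Then $\lambda_*\le0$, and hence
\begin{equation}\label{upper}
\lambda(Q)\le\Lambda(s)\qquad\text{for all }Q\in\Gamma_0(y,s).
\end{equation}
Let $V$ be the subspace given by wideness, $\pi$ the orthogonal projection onto $V$, and
$\pi^\perp:=1-\pi$. The letter $u$ always denotes a vector of $V$.

We work in the set of balls $\Hh:=\{(y,s):|y|\le a,\ s\le a\}$, where $a$ is a small constant
depending only on $n$. The constants implied by $\lesssim$, $\sim$ and $O(\cdot)$ depend only on
$n$. Until the end of Step 4 they do not depend on $a$ unless we write $\lesssim_a$. We often use
that $L(tt')\le L(t)L(t')$ and that $sL(1/s)^c\to0$ as $s\to0$ for every $c$.

Here is the plan. To each ball we attach a $k$-plane of possible velocities, whose rates of
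dilation $\lambda$ change only by $O(\sqrt{4+\lambda})$ between neighboring balls. We descend in
scale until a new free direction appears, and apply $\mathbf{(H_{k+1})}$ there. When the local
fields are glued, the errors in the derivative are of size $1$ along the planes and of size
$\sqrt{4+\lambda}$ across them. The latter are absorbed by an expansion at rate $\lambda$ across
the planes.
\medskip

{\bf STEP 1: Choice of the rates of dilation.}
For a ball $p=(y,s)$ let
$$D(p):=\{Q\in\Gamma_{l+2}(p):\ |\pi^\perp Q(y)|\le2,\ -2\le\lambda(Q)\le2L(1/s)\}.$$
Transport to $p$ the jets $P'$ given by wideness. For each $|u|\le A$ this yields $Q\in D(p)$ with
$|Q(y)-u|\le2$. So the convex set $\{\pi Q(y):Q\in D(p)\}$ comes within distance $2$ of every
such $u$. By separation, it contains every $u$ with $|u|<A-2$.

Fix $u$ with $|u|\le40n$. For $p\in\Hh$ let $J(p)$ be the interval formed by the numbers
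$\lambda(Q)$, where $Q\in\Gamma_{l+1}(p)$ satisfies
\begin{equation}\label{slice}
\pi Q(y)=u,\qquad|\pi^\perp Q(y)|\le3,\qquad-3\le\lambda(Q)\le3L(1/s).
\end{equation}
Let $p=(y,s)$ and $p'=(y',s')$ be in $\Hh$, and put $\sigma:=\max(s,s',|y-y'|)$. Choose
$Q_0\in D(y,\sigma)$ with $\pi Q_0(y)=u$, and let $Q_1$ be a transport of $Q_0$ to $p'$. Then
$$|Q_1(y')-Q_0(y)|\le\eta:=3\sigma L(1/\sigma)\le1 .$$
Write $\pi Q_1(y')=u+\eta e$ with $|e|\le1$, and choose $Q_2\in D(p')$ with $\pi Q_2(y')=u-e$.
The jet $Q:=(Q_1+\eta Q_2)/(1+\eta)$ satisfies \eqref{slice} at $p'$, and
$$|\lambda(Q)-\lambda(Q_1)|\le6\eta L(1/s')\le18\,\sigma L(1/\sigma)^2L(\sigma/s')\le
L(\sigma/s').$$
Thus $J(p')$ has a point within $2L(\sigma/s')$ of $\lambda(Q_0)$. In the same way $J(p)$ has a
point within $2L(\sigma/s)$ of $\lambda(Q_0)$. The intervals $I(p):=\sqrt{4+J(p)}$ therefore
satisfy
$$\dist(I(p),I(p'))\le\sqrt2\,d(p,p'),\qquad d(p,p'):=2+\log\frac{\sigma^2}{ss'}\quad(p\ne p').$$
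With $d(p,p):=0$, the function $d$ is a metric. Indeed, for three balls we have
$\sigma_{13}s_2\le2\sigma_{12}\sigma_{23}$, and $\log4<2$. The function
$$f(p):=\sup_{p'}\big(\inf I(p')-\sqrt2\,d(p,p')\big)$$
is $\sqrt2$-Lipschitz, and $f(p)$ lies in the closure of $I(p)$. Choose a point of $I(p)$ within
$1/2$ of $f(p)$. Since $d\ge2$ off the diagonal, we obtain jets $Q_p\in\Gamma_{l+1}(p)$ satisfying
\eqref{slice} such that $\sqrt{4+\lambda(Q_p)}$ is $2$-Lipschitz for $d$.

Do this for each vertex $u$ of a regular simplex in $V$ with center $0$ and inradius $40$ (for
$u=0$ if $k=0$). Extend the result affinely to jets $Q_p^u$, $u\in V$. Then
$Q_p^u\in\Gamma_{l+1}(p)$ for $|u|\le40$. Let $w_p\ge1$ be the maximum of
$\sqrt{4+\lambda(Q^u_p)}$ over the vertices, and put
$$b_p(u):=Q_p^u(y),\qquad\lambda_p(u):=\lambda(Q_p^u),\qquad\eta_p:=sw_p^2 .$$
The affine plane $\Pi_p:=b_p(V)$ is a graph over $V$ of slope at most $1$, with $\pi b_p(u)=u$ and
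$|b_p(0)|\le3$. Let $V_p$ be its direction. Denote by $\pi_p$, $\pi_p^\perp$ and $\pr_p$ the
orthogonal projections onto $V_p$, $V_p^\perp$ and $\Pi_p$.

For $|u|\le20$ the barycentric coordinates of $u$ are at least $1/(2n+2)$. Together with
\eqref{upper} this gives, for $|u|,|u'|\le20$,
\begin{equation}\label{rates}
\begin{gathered}
w_p^2\lesssim\min(L(1/s),\Lambda(s)),\qquad4+\lambda_p(u)\sim w_p^2,\\
|\lambda_p(u)-\lambda_p(u')|\le w_p^2|u-u'| .
\end{gathered}
\end{equation}
If $q=(z,\rho)\prec p$ then $d(p,q)^2\lesssim L(s/\rho)$, so that
\begin{equation}\label{slow}
w_q^2\lesssim w_p^2L(s/\rho),\qquad|\lambda_q(u)-\lambda_p(u)|\lesssim w_pL(s/\rho).
\end{equation}
Note that $\eta_pw_p^2=sw_p^4$ is as small as we like if $a$ is small.
\medskip

{\bf STEP 2: Loose balls.}
Call $p=(y,s)\in\Hh$ {\bf tight} if every $Q\in\Gamma_l(p)$ for which $u:=\pi Q(y)$ has norm at
most $10$ satisfies
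$$|Q(y)-b_p(u)|\le12As\,\big(1+|\lambda(Q)-\lambda_p(u)|\big).$$
Otherwise call $p$ {\bf loose}.

{\bf Claim:} If $p$ is loose or $s\le\delta$, then for $|u|\le9$ the field
\begin{equation}\label{model}
g_p^u(x):=b_p(u)+\lambda_p(u)\,\pi_p^\perp(x-y)
\end{equation}
is $O(1)$-good on $B(y,\eps s)$.

We first show that $Q_p^u$ is $O(1)$-good on this ball for $|u|\le10$. If $s\le\delta$, then
$Q_p^u$ is its own witness, by ($\Gamma$1) and ($\Gamma$2). Suppose that $p$ is loose. Let $Q$
violate the inequality above, and put $u':=\pi Q(y)$. Let $R:=t_0(Q-Q_p^{u'})$, where $t_0>0$ is
chosen so that $|R(y)|=6As$. Then $t_0<1/2$, $|\lambda(R)|<1/2$ and $R(y)\in V^\perp$. For
$0\le t\le1$ and $|u|\le11$ we have
$$Q_p^u+tR=(1-tt_0)\,Q_p^{u''}+tt_0\,Q\in\Gamma_l(p),\qquad u'':=\frac{u-tt_0u'}{1-tt_0},$$
because $|u''|\le32$.

Now let $|u|\le10$. A vector of $V_p\oplus\R R(y)$ of norm at most $As$ can be written as
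$b_p(u+h)-b_p(u)+t'R(y)$, with $|h|\le As\le1$ and $|t'|\le1/2$. The rates of the jets
$Q_p^{u+h}+(\frac12+t')R$ and $Q_p^u+\frac12R$ differ by at most $A\eta_p+1/4\le1$. So
$Q_p^u+\frac12R$ is $(k+1,l)$-wide at $p$, and by $\mathbf{(H_{k+1})}$ it is $O(1)$-good on
$B(y,\eps s)$. On this ball $|R|\lesssim s$ and $|DR|\le1$, so $Q_p^u$ is $O(1)$-good too.

To prove the claim, take a simplex that contains $B(y,s)$, with vertices $y+\xi_i$,
$|\xi_i|\le ns$. Let $\theta_i$ be its barycentric coordinates, so that $|d\theta_i|\le1/s$.
Define $u_i$ by
$$b_p(u_i)=b_p(u)-\lambda_p(u)\,\pi_p\xi_i .$$
Then $|u_i-u|\lesssim\eta_p$, so $|u_i|\le10$ and $|\lambda_p(u_i)-\lambda_p(u)|\le1$. Hence the
jet $g_i(x):=b_p(u_i)+\lambda_p(u)(x-y)$ is $O(1)$-good, with a witness $v_i$. We have
$\sum\theta_ig_i=g_p^u$, and so $\sum\theta_iv_i-g_p^u=\sum\theta_i(v_i-g_i)$. Since
$|v_i-g_i|\lesssim s$ and $F(x)$ is convex, $\sum\theta_iv_i$ is a witness for $g_p^u$.
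\medskip

{\bf STEP 3: Tight balls.}
Let $q=(z,\rho)$ be tight, let $q\prec p=(y,s)\in\Hh$, and let $|u|\le9$. We claim that
\begin{equation}\label{tight}
\dist(Q_p^u(z),\Pi_q)\lesssim sw_p .
\end{equation}
Let $Q\in\Gamma_l(q)$ be a transport of $Q_p^u$, and put $u':=\pi Q(z)$. Then
$|u'-u|\lesssim\eta_p$, so $|u'|\le10$. By ($\Gamma$2), \eqref{rates} and \eqref{slow},
\begin{align*}
|\lambda(Q)-\lambda_q(u')|&\le|\lambda(Q)-\lambda_p(u)|+|\lambda_p(u)-\lambda_q(u)|
+w_q^2|u-u'|\\
&\lesssim w_pL(s/\rho).
\end{align*}
Tightness now gives $|Q(z)-b_q(u')|\lesssim\rho L(s/\rho)w_p\lesssim sw_p$. Since
$|Q(z)-Q_p^u(z)|\le s$, this proves \eqref{tight}. We also have
$|Q_p^u(z)-b_p(u)|\lesssim\eta_p$, and therefore
\begin{equation}\label{planes}
|b_p(u)-b_q(u)|\lesssim\eta_p\quad(|u|\le9),\qquad\|\pi_p-\pi_q\|\lesssim\eta_p .
\end{equation}

{\bf STEP 4: Choice of the velocity along the planes.}
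Let $U:=B(0,a/16)$ and $s_j:=2^{-j}a$. For each $j\ge0$ choose a finite smooth partition of unity
$(\theta_p)$ on $U$, indexed by balls $p=(y,s_j)$ with $y\in U$, such that
$\operatorname{supp}\theta_p\subset B(y,s_j)$ and $\sum|d\theta_p|\lesssim1/s_j$. Define fields on
$U$ by successive projections:
$$G_{-1}:=0,\qquad G_j:=\sum_p\theta_p\cdot(\pr_p\circ G_{j-1}).$$
For $x\in U$ write $w_j:=w_{(x,s_j)}$ and $\eta_j:=s_jw_j^2$. We say that a tight ball
$q=(z,\rho)$ {\bf controls} $(x,J)$ if $\rho+|x-z|\le10s_J$. We claim that in this case, at the
point $x$ and for $0\le j\le J$,
\begin{gather}
|G_j|\le4,\qquad\dist(G_j,\Pi_q)\lesssim\eta_j,\label{G1}\\
|G_j-G_{j-1}|\lesssim\eta_j,\qquad|\pi_q(G_j-G_{j-1})|\lesssim\eta_j^2\qquad(j\ge1),\label{G2}\\
\|\pi_qDG_j\|\lesssim_a1,\qquad\|DG_j\|\lesssim_aw_j^2 .\label{G3}
\end{gather}

The balls $p$ of radius $s_j$ that matter at $x$ satisfy $q\prec p$ and $w_p\sim w_j$. For $j\ge1$
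we also have $w_j\sim w_{j-1}$. If $|G_{j-1}|\le4$, then $\pr_pG_{j-1}=b_p(u)$ with $|u|\le7$. By
\eqref{planes} this point is within $O(\eta_j)$ of $\Pi_q$, and hence so is $G_j$. The constant
obtained in this way does not depend on $j$.

For $j\ge1$ put $n_p:=\pr_pG_{j-1}-G_{j-1}$. The previous estimate for $G_{j-1}$ and
\eqref{planes} give $|n_p|\lesssim\eta_j$. As $\pi_pn_p=0$, they also give
$|\pi_qn_p|\lesssim\eta_j^2$. This is \eqref{G2}. Since $|G_0|\le3$ and $\sum\eta_j$ is small with
$a$, the bound $|G_j|\le4$ persists by induction. This proves \eqref{G1} and \eqref{G2}.

For $j\ge1$ we have
$$DG_j=\sum\theta_p\,\pi_pDG_{j-1}+\sum n_p\otimes d\theta_p .$$
So $\|DG_j\|\le\|DG_{j-1}\|+O(w_j^2)$, and therefore $\|DG_j\|\lesssim_a(j+1)^3$. The same formula
gives
\begin{align*}
\|\pi_qDG_j\|&\le\|\pi_qDG_{j-1}\|+O\big(\eta_j\|DG_{j-1}\|+\eta_j^2/s_j\big),\\
\|DG_j\|&\le\|\pi_qDG_{j-1}\|+O\big(\eta_j\|DG_{j-1}\|+w_j^2\big).
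\end{align*}
The errors in the first line are $\lesssim_a2^{-j}(j+1)^5$, so their sum is bounded. This proves
\eqref{G3}. We now fix $a$, and allow the constants to depend on it.
\medskip

{\bf STEP 5: Gluing.}
Put $\eps_k:=\eps a/16$. If the ball $p=(0,a/16)$ is loose, or if $a/16\le\delta$, then $g_p^0$ is
$O(1)$-good on $B(0,\eps_k)$ by Step 2. This field and its derivative are $O(1)$, so the zero jet is
$O(1)$-good there and we are done. Assume the contrary and define
$$\sigma(x):=\max\big(\delta,\ \inf\{\rho+|x-z|:\ (z,\rho)\text{ tight}\}\big).$$
This function is $1$-Lipschitz, and $\delta\le\sigma\le a/8$ on $U$.

For $y\in U$ let $j=j(y)$ be the integer with $\sigma(y)/2\le s_j<\sigma(y)$, and let
$p=p(y):=(y,s_j)$. Then $p$ is loose or $s_j\le\delta$. Moreover, $(y,j)$ is controlled by some
tight ball. So we can write $\pr_pG_j(y)=b_p(u_y)$ with $|u_y|\le7$. Put $g_y:=g_p^{u_y}$ and
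$\lambda_y:=\lambda_p(u_y)$. By Step 2, $g_y$ has a witness $v_y$ on $B_y:=B(y,\eps s_{j(y)})$.

Take a Whitney partition of unity $(\varphi_y)$ on $U$, indexed by finitely many points $y\in U$,
with $\operatorname{supp}\varphi_y\subset B(y,\eps s_{j(y)}/2)$ and
$\sum|d\varphi_y|\lesssim1/\sigma$. We show that
$$v:=\sum\varphi_yv_y$$
is a witness for the zero jet on $U$. Clearly $\dist(v,F)\le\delta$ and $|v|\lesssim1$.

Fix $x\in U$, put $s:=\sigma(x)$, and choose a tight ball $q=(z,\rho)$ with $\rho+|x-z|<2s$. We
consider only those $y$ for which $x\in B_y$. They satisfy $s/3\le s_{j(y)}\le2s$. Hence the numbers
$w_{p(y)}$ are all comparable to one of them, say $w$. We put $\eta:=sw^2$ and recall that
$\eta w^2\lesssim1$. The ball $q$ controls $(x',j(y))$ for every $x'$ on the segment $[x,y]$. With
$j=j(y)$ and $p=p(y)$, write
$$g_y(x)-G_j(x)=\big(\pr_pG_j(y)-G_j(y)\big)+\big(G_j(y)-G_j(x)\big)+\lambda_y\pi_p^\perp(x-y).$$
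The first and third terms are orthogonal to $V_p$ and have length $O(\eta)$. The second is
estimated by \eqref{G3}. Using \eqref{planes} and $\eta^2\lesssim s$, we get
\begin{equation}\label{compare}
|g_y(x)-G_{j(y)}(x)|\lesssim\eta,\qquad|\pi_q(g_y(x)-G_{j(y)}(x))|\lesssim s .
\end{equation}
For two such points $y,y'$ we have $|j(y)-j(y')|\le2$, so \eqref{G2} gives
\begin{equation}\label{along}
|g_y(x)-g_{y'}(x)|\lesssim\eta,\qquad|\pi_q(g_y(x)-g_{y'}(x))|\lesssim s .
\end{equation}
In particular $|u_y-u_{y'}|\lesssim\eta$. By \eqref{rates} and \eqref{slow} it follows that
$|\lambda_y-\lambda_{y'}|\lesssim w$.

The projection $\pi_q^\perp$ takes a constant value $c$ on $\Pi_q$. By \eqref{planes} and
\eqref{tight},
$$\pi_q^\perp g_y(x)=\pi_q^\perp Q_p^{u_y}(x)+O(s)=c+\lambda_y\,\pi_q^\perp(x-z)+O(sw).$$
Since $|x-z|<2s$, we obtain
\begin{equation}\label{across}
|\pi_q^\perp(g_y(x)-g_{y'}(x))|\lesssim sw .
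\end{equation}

Now fix one such $y'$. At the point $x$ we have
$$Dv=\sum\varphi_y\,Dv_y+\sum(v_y-g_{y'})\otimes d\varphi_y .$$
Let $|\xi|=1$ and $\zeta:=|\pi_q^\perp\xi|$. By \eqref{model}, \eqref{rates} and \eqref{planes},
$$\langle Dv_y\,\xi,\xi\rangle\ge\lambda_y|\pi_p^\perp\xi|^2-O(1)\ge w^2\zeta^2/C-C$$
for some $C=C(n)$. We have $|v_y-g_y|\lesssim s$, so by \eqref{along} and \eqref{across} the second
sum contributes at least $-C(1+w\zeta)$, after increasing $C$. Therefore
$$\langle Dv\,\xi,\xi\rangle\ \ge\ \frac{(w\zeta)^2}C-C\,w\zeta-2C\ \ge\ -\frac{C^3}4-2C ,$$
which is the required lower bound.
\medskip

{\bf STEP 6: The modulus of continuity.}
It remains to show that $|v(x)-v(x')|\lesssim r\Lambda(r)$ when $x,x'\in U$ and $|x-x'|\le r$. Since
$|v|\lesssim1$, we may assume that $r<a/100$. As before, let $s=\sigma(x)$.

{\bf Case I: $r\ge\eps s/100$.} Let $J\ge0$ be the largest integer with $s_J\ge4(s+r)$, so that
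$s_J\sim r$. The tight ball of Step 5 controls $(x'',J)$ for all $x''\in[x,x']$. At these points
$w_J^2\lesssim w_{(x,r)}^2\lesssim\Lambda(r)$. By \eqref{G3},
$$|G_J(x)-G_J(x')|\lesssim r\Lambda(r).$$
If $B_y$ contains $x$ or $x'$, then $j(y)\ge J$. So \eqref{compare}, \eqref{G2} and \eqref{slow}
give
$$|v(x)-G_J(x)|\lesssim\sum_{j\ge J}\eta_j\lesssim w_J^2\sum_{j\ge J}s_jL(s_J/s_j)
\lesssim r\Lambda(r).$$
The same bound holds at $x'$, and the estimate follows.

{\bf Case II: $r<\eps s/100$.} If $\varphi_y$ is nonzero at $x$ or at $x'$, then both points lie in
$B_y$. Write
$$v(x')-v(x)=\sum\varphi_y(x')\big(v_y(x')-v_y(x)\big)
+\sum\big(\varphi_y(x')-\varphi_y(x)\big)\big(v_y(x)-v(x)\big).$$
The first sum is $O(r\Lambda(r)+rw^2)$, because $v_y$ is a witness for $g_y$. The second is $O(rw)$,
by \eqref{along} and \eqref{across}. Finally, transport $Q_{p(y)}^{u_y}$ to the ball $(x,r)$. By
($\Gamma$2) and \eqref{upper} we find $\lambda_y\le1+\Lambda(r)$, so $w^2\lesssim\Lambda(r)$.

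This proves $\mathbf{(H_k)}$, and with it Theorem \ref{selection}. \qed

\end{document}
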